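\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thrm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\title{Tracers in the symmetric exclusion process:\\ local mixing and limit theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a tracer move through the symmetric simple exclusion process on $\Z^d$, $d\geq3$. Its jump rates depend in an arbitrary way on the nearby particles, which it may also block and rearrange. We show that, at every density, the tracer satisfies a strong law of large numbers and an invariance principle, and that the environment seen from it converges to a steady state. No smallness, drift or ellipticity assumption is made. This covers the random walk on the exclusion process and the tagged particle driven by a constant force, whose velocity we show to be non-zero. The proof rests on a local mixing result: if the boxes around the tracer hold about the right number of particles then, after a local shuffle, the entire future trajectory is close in total variation to the one started from equilibrium.
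\end{abstract}

\section{Introduction}\label{sect:intro}

Let $d\geq3$, give $\Z^d$ its nearest-neighbor edges, and write $|x|$ for the maximum norm. Fix a cube $W\supseteq\{-1,0,1\}^d$ centered at the origin, called the \emph{window}, and a set $H$ that is either empty or equal to $\{0\}$. A state consists of the position $X\in\Z^d$ of a \emph{tracer} and a particle configuration $\eta\in\{0,1\}^{\Z^d}$ that vanishes on $X+H$. Along each edge that does not meet $X+H$, the two values of $\eta$ are exchanged at rate $1$. In addition, if $\eta(X+\cdot)$ equals $\sigma$ on $W$, then at rate
\[
\alpha(\sigma,\sigma',z)\in[0,\infty),\qquad \sigma,\sigma'\in\{0,1\}^W,\ z\in W,
\]
the pattern $\sigma$ is replaced by $\sigma'$ and the tracer moves to $X+z$. The rate is zero unless $\sigma$ vanishes on $H$ and $\sigma'$ vanishes on $z+H$, and it is otherwise arbitrary. We call $z$ a \emph{possible jump} if some rate $\alpha(\sigma,\sigma',z)$ is positive. The tracer is \emph{conservative} if $\sigma$ and $\sigma'$ have the same number of particles whenever the rate is positive.

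We start from $X_0=0$ and write $\P_\eta$ or $\P_\pi$ when the initial configuration equals $\eta$ or has law $\pi$. Fix $\rho\in(0,1)$, and let $\nu$ be the product Bernoulli measure of density $\rho$ on $\Z^d\setminus H$. The environment seen from the tracer is the Markov process $\xi_t=\eta_t(X_t+\cdot)$.

\begin{thrm}\label{thrm:main}
Let $d\geq3$ and $\rho\in(0,1)$. If $d=3$, assume that the tracer is conservative. There exist $v\in\R^d$, a covariance matrix $\Sigma$ and a stationary law $\mu$ of $(\xi_t)$ such that, for $\nu$-almost every $\eta$, the following hold under $\P_\eta$.
\begin{enumerate}
\item[(i)] $X_t/t\to v$ almost surely.
\item[(ii)] As $n\to\infty$, the process $\big(n^{-1/2}(X_{nt}-vnt)\big)_{t\geq0}$ converges in law to a Brownian motion with covariance $\Sigma$.
\item[(iii)] The law of $\xi_t$ converges weakly to $\mu$.
\end{enumerate}
Moreover, $\theta\cdot\Sigma\theta=0$ if and only if $\theta$ is orthogonal to every possible jump.
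\end{thrm}

When $H=\emptyset$ and $\sigma'=\sigma$, the tracer does not affect the particles, and the model is the \emph{random walk on the exclusion process}. In dimension one, limit theorems for such walks were obtained under a strong drift in \cite{ASV}, and for very fast or very slow particles in \cite{HS}. Hil\'ario, Kious and Teixeira \cite{HKT} proved a law of large numbers for all but at most two densities, and this was reduced to one density in \cite{CKR}. These last two works use the order structure of $\Z$. In higher dimensions, the closest result is due to Bethuelsen and V\"ollering \cite{BV}. It concerns a walk on a Poisson system of \emph{independent} particles, on which the walk has no effect, and gives a law of large numbers for $d\geq5$ and an invariance principle for $d\geq9$. As far as we know, for the exclusion process even the existence of the velocity, for general rates, was open in every dimension $d\geq2$.

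A second example is the \emph{driven tracer}. Here $H=\{0\}$, and the tracer jumps to a vacant neighbor $X+z$ at rate $a(z)>0$. The force acting on it is the vector $F$ with $F_i=\log(a(e_i)/a(-e_i))$.

\begin{thrm}\label{thrm:driven}
Let $d\geq3$ and $\rho\in(0,1)$. The driven tracer satisfies (i)--(iii) with a positive definite matrix $\Sigma$. If $F\neq0$, then $F\cdot v>0$.
\end{thrm}

If a tagged particle has the same rates as the other particles, then $\nu$ is stationary for $(\xi_t)$, and invariance principles are classical \cite{KV,SVY}. A force on the tracer alone destroys this stationarity, and no formula for the steady state is available. Landim, Olla and Volchan \cite{LOV} showed that in dimension one the displacement has order $\sqrt t$. For $d\geq3$, Loulakis \cite{Lou} established the Einstein relation, which concerns the limit $F\to0$. We are not aware of an earlier law of large numbers or central limit theorem at a fixed force in these dimensions.

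The difficulty is that the exclusion process relaxes slowly. After time $t$, a typical initial configuration still shifts the local density by about $t^{-d/4}$. A tracer that looks at a few sites per unit time is therefore expected to meet about $\sum_tt^{-d/4}$ sites where its environment differs from a coupled stationary one. This sum is infinite for $d=3,4$. Furthermore, the tracer chooses where to look according to what it has already seen, and its motion is not monotone in the configuration.

Our starting point is \emph{local mixing}, which was introduced by Sinclair and Stauffer \cite{SS} (see also \cite{PSSS}) and developed by Gracar and Stauffer \cite{GS}. The principle is that a deterministic configuration with the right particle counts in boxes becomes, after a diffusive time, as good as a fresh stationary one. The paper \cite{GS} shows that robust heat kernel estimates suffice for this, with no local limit theorem. There the particles are independent, and the conclusion is a stochastic domination with a small loss of density. We need a comparison without any loss. We obtain one by comparing only what the tracer reads. For a likelihood ratio, the relevant sum is $\sum_t(t^{-d/4})^2$, which is finite exactly when $d\geq3$. Square summability plays a similar role for chains of infinite order in \cite{JO}.

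A \emph{box} is a product of finite intervals of $\Z$. Set $\kappa=d-1.496$. We say that $\eta$ is \emph{balanced at scale $\ell$} if
\begin{equation}\label{eq:balanced}
\Big|\sum_{x\in A}(\eta(x)-\rho)\Big|\leq\ell^{\kappa}\quad\text{for every box $A\subseteq[-\ell^7,\ell^7]^d$ with sides at most $\ell$.}
\end{equation}
Let $G_m$ be the set of configurations that are balanced at every integer scale $\ell\geq m$.

\begin{thrm}\label{thrm:simple}
For all large enough $m$ there exists $c_m>0$ with the following property. For every $\eta\in G_m$ there is a probability measure $\pi$ such that $\P_\eta[X_1=0,\ \xi_1\in\cdot\,]\geq c_m\pi$, and the laws of $(X_t)_{t\geq0}$ under $\P_\pi$ and $\P_\nu$ are at total variation distance at most $Cm^{-0.48}$.
\end{thrm}

To prove this, we follow the law of the unread particles given everything the tracer has learned. Each reading makes the $n$-point correlations of this law depend on the $(n+1)$-point ones. The law stays \emph{strongly Rayleigh} in the sense of Borcea, Br\"and\'en and Liggett \cite{BBL}, and we use this to close the hierarchy at $n=2$. Our method does not cover $d\leq2$.

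Section~\ref{sect:setup} constructs the process and collects facts about heat kernels and strongly Rayleigh measures. Section~\ref{sect:mixing} contains the precise local mixing result. In Section~\ref{sect:extensions} we extend it to deterministic configurations, which gives Theorem~\ref{thrm:simple} and a coupling of two tracers. Theorems~\ref{thrm:main} and~\ref{thrm:driven} are proved in Section~\ref{sect:limits}.

\section{Construction, heat kernel estimates and negative dependence}\label{sect:setup}

Constants $c,C$ may change from line to line. They depend only on the parameters of the model and on their subscripts.

We place on each site $x$ a \emph{card} of \emph{color} $\eta(x)$. Cards become \emph{marked} when the tracer reads them. Let $\cO_t$ be the finite set of sites that hold marked cards at time $t$; initially it is $H$. An edge is \emph{exposed} at time $t$ if it meets $\cO_{t-}$, and \emph{hidden} otherwise. Each edge $e$ has two independent Poisson clocks $N_e$ and $N'_e$ of rate $1$. It obeys $N_e$ while exposed and $N_e'$ while hidden. When the clock it obeys rings, the two cards on $e$ are swapped. This applies to all edges, including those that meet $X+H$. We write $\tau_e$ for the transposition of the endpoints of $e$.

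The tracer has its own Poisson clock, of rate $\Lambda>\max_\sigma\sum_{\sigma',z}\alpha(\sigma,\sigma',z)$, whose rings carry independent uniform variables. An \emph{action} occurs when this clock rings, and also immediately after a swap along an edge that meets $X+H$. During an action, the tracer first \emph{reads} and marks the unmarked cards in $X+W$, one at a time in a fixed order. If the action was caused by a swap, it then recolors the two swapped cards so as to restore $\eta$. Otherwise it uses the uniform variable to perform the move $(\sigma',z)$ with probability $\alpha(\sigma,\sigma',z)/\Lambda$, again by recoloring cards.

This produces the process of Section~\ref{sect:intro}. Only marked cards are ever recolored, and $X+H\subseteq\cO$ between actions. The actions form a Poisson process of rate $\Lambda+2d|H|$. The \emph{record} $\cF_t$ is the $\sigma$-field generated, up to time $t$, by the clocks $N_e$, the clock of the tracer with its uniform variables, and the colors read. It determines $X$, $\cO$ and the colors of the marked cards up to time $t$.

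Let $\Delta\phi(x)=\sum_{y\sim x}(\phi(y)-\phi(x))$, let $P_h=e^{h\Delta}$, and let $p_h(x,y)$ be its kernel. By a \emph{random walk} we mean the walk with generator $\Delta$. We write $\nabla_e\phi$ for the difference of $\phi$ along $e$, and $\langle\phi,\psi\rangle=\sum_x\phi(x)\psi(x)$. The kernel $p_h(x,\cdot)$ is a product of symmetric unimodal one-dimensional kernels, and we use the standard bounds
\begin{gather}
p_h(x,y)\leq C(1+h)^{-d/2},\qquad \int_0^\infty p_h(x,y)\,dh\leq C(1+|x-y|)^{2-d},\label{eq:hk}\\
\max_e|\nabla_ep_h(x,\cdot)|\leq C(1+h)^{-(d+1)/2},\qquad \sum_e|\nabla_ep_h(x,\cdot)|\leq C(1+h)^{-1/2},\label{eq:grad}\\
\|\Delta p_h(x,\cdot)\|_1+\sum_{e\text{ from $B$ to $B^c$}}|\nabla_ep_h(x,\cdot)|\leq C/h\quad\text{for every box }B,\label{eq:lap}\\
\P[\text{a random walk moves distance $a$ by time }h]\leq Ce^{-c\min\{a^2/h,\,a\}}.\label{eq:exit}
\end{gather}
Differentiating $\|P_u\phi\|_2^2$ in $u$ gives
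\begin{equation}\label{eq:energy}
\int_h^\infty\sum_e(\nabla_eP_u\phi)^2\,du=\tfrac12\|P_h\phi\|_2^2.
\end{equation}

Let $\psi_u$ be either $\eta_u$ or $\one_{\cO_u}$, let $A$ be a finite set, and put $\phi_u=P_{t-u}\one_A$. Compensating the swaps in $\langle\phi_u,\psi_u\rangle$ yields
\begin{equation}\label{eq:duhamel}
\sum_{x\in A}\psi_t(x)=\langle\phi_0,\psi_0\rangle+\mathcal M_t+\sum_{\text{actions at }u\leq t}\langle\phi_u,\delta\psi_u\rangle,
\end{equation}
where $\delta\psi_u$ is the change made by the action. Here $(\mathcal M_u)_{u\leq t}$ is a martingale whose jump at time $u$ is at most $\|\phi_u\|_\infty$. By \eqref{eq:energy}, its predictable quadratic variation up to time $u$ is at most $\frac12\|\phi_u\|_2^2$.

The next lemma turns box counts into heat kernel averages.

\begin{lemma}\label{lem:smooth}
Let $\eta\in G_m$, $h\geq m^2$ and $|x|\leq h^3$. If $B$ is a box or all of $\Z^d$, then $|P_h((\eta-\rho)\one_B)(x)|\leq Ch^{-0.747}$.
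\end{lemma}

\begin{proof}
We may assume that $h$ is large. By unimodality, $p_h(x,\cdot)=\sum_Aa_A\one_A$, where $A$ ranges over the boxes centered at $x$, $a_A\geq0$ and $\sum_Aa_A=p_h(x,x)$. Put $\ell=\lceil\sqrt h\log h\rceil$. Applying \eqref{eq:balanced} to $A\cap B$, the boxes with sides at most $\ell$ contribute at most $Ch^{-d/2}\ell^\kappa\leq Ch^{-0.748}\log^dh$. For the other boxes, summation by parts and \eqref{eq:exit} give $\sum a_A|A|\leq C\ell e^{-c\log^2h}$.
\end{proof}

A law on $\{0,1\}^n$ is \emph{strongly Rayleigh} if its generating polynomial $g(s)=\E\prod_is_i^{\eta(i)}$ does not vanish when all $s_i$ have positive imaginary part. On a countable set we require this of all finite marginals. We need the following results from \cite{BBL}; part (b) is due to Br\"and\'en \cite{Bra}.

\begin{prop}\label{prop:SR}
\begin{enumerate}
\item[(a)] Point masses, and uniform laws on configurations with a fixed number of particles in a finite set, are strongly Rayleigh. The property is preserved by products, marginals, relabeling of sites, conditioning on the value at one site, and symmetric exclusion dynamics.
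\item[(b)] A strongly Rayleigh law satisfies $\partial_ig\,\partial_jg\geq g\,\partial_i\partial_jg$ on all of $\R^n$, for $i\neq j$.
\item[(c)] For a strongly Rayleigh law on a finite set, the conditional law given that there are $k$ particles is stochastically increasing in $k$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:SR}
Let $\eta$ have a strongly Rayleigh law. For distinct sites put $f(x_1,\dots,x_n)=\E\prod_i(\eta(x_i)-\rho)$.
\begin{enumerate}
\item[(a)] Distinct sites have non-positive covariance, and $\sum_{y\neq x}|\operatorname{Cov}(\eta(x),\eta(y))|\leq\frac14$.
\item[(b)] Let $a_1,a_2,a_3>0$. If $|f(x_i)|\leq a_i$ and $|f(x_i,x_j)|\leq a_ia_j$ for all $i\neq j$, then $|f(x_1,x_2,x_3)|\leq11a_1a_2a_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sign in (a) is Proposition~\ref{prop:SR}(b) at $s=(1,\dots,1)$. By Proposition~\ref{prop:SR}(c), $\eta(x)$ has non-negative covariance with $\sum_{y\in A}\eta(y)$ for every finite $A\ni x$. Hence the sum in (a) is at most $\operatorname{Var}\eta(x)$.

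For (b), put $\zeta_i=\eta(x_i)-\rho$. Proposition~\ref{prop:SR}(b) at $(1,1,s)$ gives
\[
\E[\zeta_1\psi]\,\E[\zeta_2\psi]\geq\E[\psi]\,\E[\zeta_1\zeta_2\psi]
\]
for $\psi=s^{\eta(x_3)}$, because centering does not change the difference of the two sides. By homogeneity and continuity, this holds for every real function $\psi$ of $\eta(x_3)$. Take $\psi=1\pm\zeta_3/(2a_3)$. The left side is at most $\frac94a_1a_2$, and $\E\psi\geq\frac12$. Thus $f(x_1,x_2)\pm f(x_1,x_2,x_3)/(2a_3)\leq\frac92a_1a_2$, which proves (b).
\end{proof}

\section{Local mixing along the path of the tracer}\label{sect:mixing}

In this section the process starts at a large integer time $L$, with $X_L=0$, $\cO_L=H$ and a configuration of law $\pi$. The tracer need not be conservative.

We first describe the conditional law of the unmarked colors given $\cF_t$. Fix the clocks $N_e$, the clock of the tracer with its uniform variables, and a list of answers to the readings. These data determine which edges are hidden and which sites are read at each time, without reference to the clocks $N'_e$. Consequently, the conditional law evolves by three operations:
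\begin{itemize}
\item it follows the symmetric exclusion dynamics on the hidden edges;
\item it is relabeled by $\tau_e$ when an exposed edge $e$ rings;
\item when a site is read, it is conditioned on the color found, and the site is deleted.
\end{itemize}
If $\pi$ is strongly Rayleigh, the conditional law is therefore always strongly Rayleigh. If $\pi=\nu$, it is always a product measure of density $\rho$.

For $\bx=(x_1,\dots,x_n)$ define
\[
f_t(\bx)=\E_\pi\Big[\prod_i(\eta_t(x_i)-\rho)\,\Big|\,\cF_t\Big]
\]
if the $x_i$ are distinct and unmarked, and $f_t(\bx)=0$ otherwise. These are conditional analogues of the correlation functions in \cite{FPSV}. Let $\tau_e$ act on every coordinate. Apart from readings,
\begin{equation}\label{eq:filter}
df_t=\sum_{e}(f_t\circ\tau_e-f_t)\,dt+\sum_{e\text{ exposed}}(f_{t-}\circ\tau_e-f_{t-})\,(dN_e-dt).
\end{equation}
When a site $z$ is read, $f(\by)$ is set to $0$ if $\by$ contains $z$. Otherwise it changes by
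\begin{equation}\label{eq:J}
J(\by)=\frac{f(\by,z)-f(\by)f(z)}{q(1-q)}\,(\eta(z)-q),\qquad q=\rho+f(z),
\end{equation}
where $f$ is taken just before the reading. We put $J(\by)=0$ if $\by$ contains $z$. Note that $J$ has conditional mean zero.

We will bound $f_t$ by the functions
\[
b_t(x)=t^{-0.74}w_t(x),\qquad b_t(x,y)=t^{-1.46}w_t(x)w_t(y),\qquad\text{where } w_t(x)=1+|x|/t^2.
\]

\begin{mydef}\label{def:adm}
A law $\pi$ is \emph{$L$-admissible} if it is strongly Rayleigh and, for all $x,y$ and $h\geq0$,
\[
|P_hf_L(x)|\leq(L+h)^{-0.745}w_{L+h}(x),\qquad|f_L(x,y)|\leq L^{-1.48}w_L(x)w_L(y).
\]
\end{mydef}

Let $S$ be the infimum of the times $t\geq L$ at which the following condition fails:
\begin{equation}\label{eq:hyp}
X_t+W\subseteq[-t^2,t^2]^d,\quad\text{and}\quad|f_t(\bx)|\leq b_t(\bx)\text{ for all $\bx$ with one or two coordinates.}
\end{equation}
We treat each swap and each single reading as a separate step, and check \eqref{eq:hyp} after every step. By \eqref{eq:filter} and \eqref{eq:J}, $S$ is a function of the record, so it is also defined under $\P_\nu$.

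\begin{thrm}\label{thrm:mixing}
There exist $L_0$ and $C$ such that the following holds for $L\geq L_0$ and every $L$-admissible $\pi$. For each $t\geq L$, the measure $\P_\pi[\,\cdot\,;S>t]$ has on $\cF_t$ a density $V_t$ with respect to $\P_\nu$, and
\[
\E_\nu|V_t-1|\leq CL^{-0.24},\qquad\big|\E_\pi[\Psi;S>t]-\E_\nu[\Psi V_t]\big|\leq Ct^{-0.24}
\]
for every $\cF_\infty$-measurable $\Psi$ with $|\Psi|\leq1$. In particular, $\P_\pi$ and $\P_\nu$ are at total variation distance at most $CL^{-0.24}$ on $\cF_\infty$.
\end{thrm}

The main work is to show that $S$ is unlikely to be finite. Fix an integer $t\geq L$. We say that an event is \emph{very likely} if its probability is at least $1-C_Mt^{-M}$ for every $M$, uniformly in $\pi$ and $L$. For instance, it is very likely that
\begin{equation}\label{eq:actions}
\text{every unit interval in $[L,t+1]$ contains at most $\log^2t$ actions.}
\end{equation}
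Put
\[
s=\max\{L,\,t-t^{0.7}\},\qquad r=t^{1/(100(d+1))}.
\]
Let $D$ be the set of sites within distance $r$ of a site that is marked at some time in $[s-r,s]\cap[L,\infty)$. A tuple $\bx$ is \emph{clear} if none of its coordinates lies in $D$ and, when it has two coordinates, $|x_1-x_2|>r$. We will show that $|f_s|$ is much smaller than $b_t$ at clear tuples, and that $f_t$ is essentially an average of $f_s$ over clear tuples.

To describe this average, fix the record and take a fresh copy of the clocks $N'_e$. A \emph{replica} started from an unmarked site follows the swaps along exposed edges, uses the fresh clocks on hidden edges, and dies when its site is read. Let $K(y,x)$ be the conditional probability, given the record, that a replica started at $y$ at time $s$ is alive at $x$ at time $t$. We set $K(y,x)=0$ for $y\in\cO_s$. The marked cards are obstacles whose positions depend on the behavior of the tracer, so we have no local limit theorem for $K$. An upper bound will be enough.

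\begin{lemma}\label{lem:kernel}
If $s>L$, it is very likely that $K(y,x)\leq t^{-1.04}$ for all $|x|,|y|\leq t^5$.
\end{lemma}

\begin{proof}
We first show that marked cards do not fill up small cubes. Let $A$ be a cube of side $\lceil\log^{1/2}t\rceil$ and let $u\leq t$. Apply \eqref{eq:duhamel} to $\one_\cO$ on $[L,u]$. The first term is at most $1$. The martingale has jumps at most $1$ and quadratic variation at most $|A|/2$. An action at time $u'$ contributes at most $|W|\min\{1,C|A|(u-u')^{-3/2}\}$, so by Lemma~\ref{lem:poisson} the exponential of the last sum has mean at most $\exp(C|A|^{2/3})$. With Lemma~\ref{lem:bernstein} we get
\[
\P_\pi\big[|A\cap\cO_u|\geq|A|-1\big]\leq Ce^{-c|A|}\leq Ce^{-c\log^{3/2}t}.
\]
Hence it is very likely that, at all integer times up to $t$, every such cube in $[-t^6,t^6]^d$ contains at least two unmarked sites.

Fix an integer $k$. Start replicas $Z^1,\dots,Z^k$ at $y$ at time $s$, each with its own fresh clocks. A dead replica continues to move, using its own clocks on all edges. Without conditioning on the record, each $Z^i$ is a random walk. Call two replicas \emph{paired} when both are alive and they occupy the same site. Living replicas sit at unmarked sites, and an exposed edge has at most one unmarked endpoint. So two replicas can jump simultaneously only when they are paired.

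Suppose that $Z^i$ and $Z^j$ are paired at a site $y_0$ at an integer time. Take a shortest lattice path $y_0,\dots,y_l$ to another unmarked site. On a very likely event, $l\leq C\log^{1/2}t$ at all such times. Consider the clock of the tracer and all clocks of edges that meet the path or $X+H$. With conditional probability at least $e^{-C_kl}/l!=t^{-o(1)}$, their only rings in the next unit of time are the following, in this order: the clocks $N_e$ of $\{y_0,y_1\},\dots,\{y_{l-2},y_{l-1}\}$, and then the fresh clock of $Z^i$ on $\{y_{l-1},y_l\}$. If the path meets $X+H$, both replicas are carried there and die. Otherwise no action occurs, both are carried to $y_{l-1}$, and the last ring separates them.

Put $\delta=1/(200d)$. By the previous paragraph, it is very likely that no period of pairing lasts longer than $t^{\delta/3}$. After two replicas separate, their difference is a random walk run at double speed until they meet again. By transience, the number of periods has a geometric tail. Thus it is very likely that the total time during which some replicas are paired is at most $t^{\delta/2}$.

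Define $\tilde Z^i$ by using the jumps of $Z^i$ while it is not paired, and independent new jumps while it is paired. The $\tilde Z^i$ jump in each direction at rate $1$ and never simultaneously, so they are independent random walks. It is very likely that $|Z^i_t-\tilde Z^i_t|\leq t^\delta$ for all $i$. The replicas are independent given the record, so \eqref{eq:hk} gives
\[
\E_\pi[K(y,x)^k]\leq\P_\pi[Z^1_t=\dots=Z^k_t=x]\leq\big(Ct^{d\delta}(t-s)^{-3/2}\big)^k+C_{k,M}t^{-M}.
\]
The first term on the right is $(Ct^{-1.045})^k$. Since $k$ and $M$ are arbitrary, Markov's inequality and a union bound conclude the proof.
\end{proof}

\begin{lemma}\label{lem:clear}
Let $\pi$ be $L$-admissible and $s>L$. It is very likely that either $S<t$, or
\[
|f_s(\bx)|\leq Cr^{-1/3}b_t(\bx)
\]
for every clear $\bx$ with one or two coordinates, all in $[-t^5,t^5]^d$.
\end{lemma}

\begin{proof}
Fix $\bx$ with $n\in\{1,2\}$ coordinates, and put $b=b_t(\bx)$. Let $\phi^i_u=p_{s-u}(x_i,\cdot)$ and $\phi_u(\by)=\prod_i\phi^i_u(y_i)$. Let $s_1=\max\{L,s/2\}$, and set $s_0=L$ if $n=1$ and $s_0=s_1$ if $n=2$. Times in $[s_1,s]$ are called \emph{late}, and times in $[s_0,s_1)$ are called \emph{early}. Early times occur only if $n=1$, and at such times $\|\phi_u\|_\infty\leq Ct^{-3/2}$.

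Number the readings in $(s_0,s]$ by $k$. Let $u_k$, $z_k$ and $J_k$ be the time, the site and the increment \eqref{eq:J} of the $k$-th reading, and let $f_{k-}$ be the value of $f$ just before it. By \eqref{eq:filter},
\[
f_s(\bx)=\langle\phi_{s_0},f_{s_0}\rangle+I_1+I_2-I_3-I_4,
\]
where
\begin{gather*}
I_1=\int_{s_0}^s\sum_{e\text{ exposed}}\langle\phi_u\circ\tau_e-\phi_u,f_{u-}\rangle\,(dN_e-du),\qquad I_2=\sum_k\langle\phi_{u_k},J_k\rangle,\\
I_3=\sum_k\sum_{\by\ni z_k}\phi_{u_k}(\by)f_{k-}(\by),\qquad I_4=2\cdot\one_{\{n=2\}}\int_{s_0}^s\sum_{e=\{y,y'\}}\nabla_e\phi^1_u\,\nabla_e\phi^2_u\,f_u(y,y')\,du.
\end{gather*}
The term $I_4$ is the difference between the generators of two stirred cards and of two independent walks. We stop all these processes at $S$, so that \eqref{eq:hyp} applies to their integrands, and we work on the event \eqref{eq:actions}.

At late times $b_u$ is comparable to $b_t$. Also $w_t(y)\leq w_t(x_i)w_t(y-x_i)$, and the last factor is at most $2$ unless $|y-x_i|>t^2$. By \eqref{eq:exit}, such $y$ contribute at most $Ce^{-t}b$ to the sums below. So at late times we may bound $|f_u|$ by $Cb$.

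\emph{The initial term.} If $s_0=L$, admissibility bounds it by $Ct^{-0.005}b$. Otherwise $n=2$ and $s_0=s/2$. For distinct unmarked $y,y'$, the value $f(y,y')$ is a conditional covariance plus $f(y)f(y')$. By Lemma~\ref{lem:SR}(a) and \eqref{eq:hyp}, the term is at most
\[
Ct^{-3/2}+Ct^{-1.48}w_t(x_1)w_t(x_2)\leq Ct^{-0.02}b.
\]

\emph{The term $I_1$.} At early times we use $|f|\leq1$. The jumps are at most $Ct^{-3/2}$, and by \eqref{eq:energy} so is the quadratic variation. By Lemma~\ref{lem:bernstein}, this part is very likely to be at most $t^{-0.745}\leq t^{-0.005}b$.

At late times the integrand is at most $Cb\sum_i|\nabla_e\phi^i_u|$. Remove from the integral all pairs $(e,u)$ such that $u>s-r$ and both endpoints of $e$ are within distance $r$ of some $x_i$. This deterministic restriction does not change the integral when $\bx$ is clear. By \eqref{eq:hk}, \eqref{eq:exit} and \eqref{eq:energy}, the restricted martingale has jumps at most $Cr^{-3/2}b$ and quadratic variation at most $Cr^{-3/2}b^2$. It is thus very likely to be at most $r^{-1/2}b$.

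\emph{The term $I_2$.} By \eqref{eq:hyp}, $w_{u_k}(z_k)\leq2$. So for large $L$ the number $q$ in \eqref{eq:J} is bounded away from $0$ and $1$. Lemma~\ref{lem:SR}(b), with $a_i=u_k^{-0.73}w_{u_k}(y_i)$, bounds the three-point function. For $\by$ with one or two coordinates we obtain
\begin{equation}\label{eq:Jbound}
|J_k(\by)|\leq Cu_k^{-0.72}\,b_{u_k}(\by).
\end{equation}
Hence the late increments of $I_2$ are at most $Ct^{-0.72}b$. For $n=1$, Lemma~\ref{lem:SR}(a) gives $\|J_k\|_1\leq C$, so the early increments are at most $Ct^{-3/2}\leq Ct^{-0.72}b$ as well. The increments are martingale differences, and there are at most $|W|t\log^2t$ of them. By Lemma~\ref{lem:bernstein}, it is very likely that $|I_2|\leq t^{-0.2}b$.

\emph{The term $I_3$.} An early reading contributes at most $Ct^{-3/2}u_k^{-0.74}$. These contributions add up to at most $Ct^{-1.24}\log^2t\leq Ct^{-0.4}b$. A late reading contributes at most $Cb\sum_i\phi^i_{u_k}(z_k)$. This is at most $Cb(s-u_k)^{-3/2}$ if $u_k\leq s-r$. It is at most $Cbe^{-cr}$ if $u_k>s-r$ and $\bx$ is clear. So $|I_3|\leq Cbr^{-1/2}\log^2t$.

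\emph{The term $I_4$.} If $\bx$ is clear, then \eqref{eq:hk} gives
\[
|I_4|\leq Cb\sum_{|a|\leq1}\int_0^\infty p_{2h}(x_1,x_2+a)\,dh+Cte^{-t}b\leq Cb/r.
\]
Adding these bounds and taking a union bound over $\bx$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:mixing}]
We claim that, if $L_0$ is large enough, then for every integer $t\geq L$,
\begin{equation}\label{eq:S}
\P_\pi[t\leq S<t+1]\leq C_Mt^{-M}.
\end{equation}
We first deduce the theorem from this claim. The clocks have the same law under $\P_\pi$ and $\P_\nu$. A reading at $z$ gives color $1$ with conditional probability $\rho+f(z)$ under $\P_\pi$, and $\rho$ under $\P_\nu$. So the likelihood ratio of the record stopped at $t\wedge S$ is
\[
\Phi_t=\prod_k\Big(1+f_{k-}(z_k)\,\frac{\eta(z_k)-\rho}{\rho(1-\rho)}\Big),
\]
where the product runs over the readings up to $t\wedge S$. Under $\P_\nu$, a factor at time $u$ has conditional mean $1$ and variance at most $Cu^{-1.48}$. Actions occur at a constant rate and contain at most $|W|$ readings. Hence $\Phi$ is a martingale, and $\Phi_t^2\exp(-C\int_L^tu^{-1.48}du)$ is a supermartingale. It follows that $\Phi_t$ converges in $L^2$, with
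\[
\E_\nu(\Phi_\infty-\Phi_t)^2\leq Ct^{-0.48}.
\]
We have $V_t=\Phi_t\one_{\{S>t\}}$ and $\Phi_L=1$, so $\E_\nu|V_t-1|\leq CL^{-0.24}+\P_\pi[S\leq t]$. The measures $\P_\pi$ and $\Phi_\infty\P_\nu$ give the same law to the record stopped at $S$. Therefore
\[
\big|\E_\pi[\Psi;S>t]-\E_\nu[\Psi V_t]\big|\leq2\P_\pi[t<S<\infty]+\E_\nu|\Phi_\infty-\Phi_t|.
\]
Together with \eqref{eq:S}, these bounds give the theorem.

We now prove \eqref{eq:S}. Fix the record and one fresh copy of the hidden clocks. For a step at a time $t'\in[t,t+1]$ and a tuple $\bx$ of distinct unmarked sites, trace the replica paths backwards from $\bx$. They remain at unmarked sites. Let $\gamma_u$ be their positions at time $u$, and let $\hat\P$ and $\hat\E$ refer to the fresh clocks. Solving the linear equation \eqref{eq:filter} between readings gives
\begin{equation}\label{eq:back}
f_{t'}(\bx)=\hat\E\Big[f_s(\gamma_s)+\sum_kJ_k(\gamma_{u_k})\Big],
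\end{equation}
where the sum runs over the readings after time $s$, up to the step considered. If some $|x_i|>t^4$, then $b_{t'}(\bx)>1$ and the bound in \eqref{eq:hyp} is automatic. So we consider only $|x_i|\leq t^4$.

It is very likely that, simultaneously for all such $t'$ and $\bx$,
\begin{equation}\label{eq:loc}
\hat\P[\text{some coordinate of $\gamma$ moves further than $t$ during }[s,t']]\leq t^{-10}.
\end{equation}
To see this, consider the conditional probability that a replica started at $y$ at time $s$ visits $[-t^4,t^4]^d$ and has a range of diameter greater than $t$ by time $t+1$. Twice the sum of these probabilities over $y$ bounds the left side of \eqref{eq:loc}. A replica is a random walk when we do not condition on the record, so by \eqref{eq:exit} this sum has mean at most $Ce^{-ct}$.

Assume that $s>L$. We show that $\gamma_s$ is usually clear. On \eqref{eq:actions} there are at most $Ct\log^2t$ marked cards. It is then very likely that exposed edges ring at most $Crt\log^2t$ times during $[s-r,s]$, which gives
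\[
|D|\leq Cr^{d+1}t\log^2t\leq t^{1.02}.
\]
Let $g(y)$ be the $\hat\P$-probability that $y$ is a coordinate of $\gamma_s$. Conditioning on $\gamma_t$, Lemma~\ref{lem:kernel} and \eqref{eq:loc} give $g(y)\leq Ct^{-1.04}$ for all $y$. Hence $\gamma_s$ meets $D$ with $\hat\P$-probability at most $Ct^{-0.02}$. The set of coordinates of $\gamma_s$ is obtained from a deterministic set by exclusion dynamics and relabelings, so its law is strongly Rayleigh. By Lemma~\ref{lem:SR}(a), the probability that two coordinates are within distance $r$ is at most
\[
\sum_{|y-y'|\leq r}g(y)g(y')\leq Cr^dt^{-1.04}.
\]
So it is very likely that $\hat\P[\gamma_s\text{ is not clear}]\leq Ct^{-0.02}$ for all $t'$ and $\bx$.

Work on all these very likely events and on that of Lemma~\ref{lem:clear}. Suppose that \eqref{eq:hyp} holds before the step considered. Then \eqref{eq:Jbound} applies to every reading in \eqref{eq:back}, and there are at most $Ct^{0.7}\log^2t$ of them. We obtain
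\[
|f_{t'}(\bx)|\leq C\big(r^{-1/3}+t^{-0.02}+t^{0.7-0.72}\log^2t\big)\,b_t(\bx)+Ct^{-9}\leq\tfrac12b_{t'}(\bx).
\]
The same bound holds when $s=L$, because admissibility then gives $|f_s|\leq Ct^{-0.005}b_t$ at every tuple. Finally, \eqref{eq:actions} gives $|X_{t'}|\leq Ct\log^2t$. Only finitely many tuples are involved, and $f$ is continuous between steps. Hence $S$ cannot lie in $[t,t+1)$, which proves \eqref{eq:S}.
\end{proof}

\section{Extension to deterministic configurations}\label{sect:extensions}

A point mass is not admissible. It becomes admissible once the colors near the tracer have been shuffled, and this happens with positive probability.

\begin{lemma}\label{lem:doeblin}
For all large enough $m$ there exists $c_m>0$ such that, for every $\eta\in G_m$, there is an $m^2$-admissible law $\pi$ with $\P_\eta[X_1=0,\ \xi_1\in\cdot\,]\geq c_m\pi$.
\end{lemma}

\begin{proof}
Let $L=m^2$, $R=L^4$ and $B=[-R,R]^d$. To sample from $\pi$, permute the colors of $\eta$ in $B\setminus H$ uniformly, and independently run the exclusion process on $B^c$ for one unit of time. This law is strongly Rayleigh.

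With a positive probability that does not depend on $\eta$, the interval $[0,1]$ contains no action and no swap between $B$ and $B^c$. Given this event, the two regions evolve independently. Since $B\setminus H$ is connected, each of its permutations has positive probability. This gives $c_m$.

Let $\zeta=\eta-\rho$, and let $\bar\zeta$ be its average on $B\setminus H$. By \eqref{eq:balanced}, $|\bar\zeta|\leq CR^{-1.496}$. For distinct $x,y\in B\setminus H$ we have $f_L(x)=\bar\zeta$ and $f_L(x,y)=\bar\zeta^2+O(R^{-d})$. Using the trivial bound outside $B$, we get for all $x,y$
\[
|f_L(x)|\leq C\,\frac{1+|x|}{R},\qquad|f_L(x,y)|\leq C\,\frac{(1+|x|)(1+|y|)}{R^2}.
\]
This gives the second condition of Definition~\ref{def:adm}, and also the first one for $h\leq L$.

Let $h>L$. The first condition is trivial if $|x|>h^3$, so let $|x|\leq h^3$. By \eqref{eq:lap}, running the exclusion process on $B^c$ for unit time changes $P_hf_L(x)$ by at most $C/h$. Hence
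\[
|P_hf_L(x)|\leq|P_h\zeta(x)|+|P_h(\zeta\one_B)(x)|+|\bar\zeta|\min\{1,CR^dh^{-d/2}\}+C/h.
\]
The third term is at most $Ch^{-0.748}$. By Lemma~\ref{lem:smooth}, the total is at most $Ch^{-0.747}\leq(L+h)^{-0.745}$.
\end{proof}

Theorem~\ref{thrm:simple} follows at once from Lemma~\ref{lem:doeblin} and Theorem~\ref{thrm:mixing}.

From now on we assume the hypotheses of Theorem~\ref{thrm:main}. To use Lemma~\ref{lem:doeblin} repeatedly, we need to know that the tracer neither creates nor finds unbalanced regions. This is the only place where conservation is used.

\begin{lemma}\label{lem:balance}
\begin{enumerate}
\item[(a)] For all $t\geq0$ and $n\geq1$ we have $\P_\nu[\xi_t\notin G_n]\leq C_Mn^{-M}$.
\item[(b)] Let $m$ be large enough, $n\geq m$ and $\eta\in G_n$. With $\P_\eta$-probability at least $\frac12$, the configuration $\xi_{n^3}$ is balanced at all scales $\ell$ with $m\leq\ell<n$.
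\end{enumerate}
\end{lemma}

\begin{proof}
We claim that, for any $\eta$, $t$ and $\ell$, the following holds with $\P_\eta$-probability at least $1-C_M\ell^{-M}$. For every box $A\subseteq X_t+[-\ell^7,\ell^7]^d$ with sides at most $\ell$,
\begin{equation}\label{eq:fluct}
\Big|\sum_{x\in A}\eta_t(x)-\langle P_t\one_A,\eta\rangle\Big|\leq\tfrac12\ell^\kappa.
\end{equation}
We may assume that $\ell$ is large. Put $T_j=2^j\ell^2$ for $j\geq0$ and $T_{-1}=0$, and let $t_j=\max\{t-T_j,0\}$. We bound the contribution of $(t_j,t_{j-1}]$ to \eqref{eq:duhamel}.

Condition on the process up to time $t_j$. Except with probability $C_MT_j^{-M}$, each unit interval in $[t_j,t]$ contains at most $\log^2T_j$ actions. In that case all relevant boxes lie within distance $T_j^4$ of $X_{t_j}$, and the number of such boxes is polynomial in $T_j$.

Fix one of them. By \eqref{eq:hk}, on $(t_j,t_{j-1}]$ the martingale in \eqref{eq:duhamel} has jumps at most $C2^{-3j/2}$ and quadratic variation at most $C\ell^d2^{-3j/2}$. Let $a_j=\ell^\kappa2^{-j/4}/100$. Since $2\kappa-d\geq0.008$, Lemma~\ref{lem:bernstein} shows that its increment exceeds $a_j$ in absolute value with probability at most $2\exp(-cT_j^{0.004})$.

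If $d\geq4$, an action at time $t-h$ contributes at most $C\min\{1,\ell^dh^{-d/2}\}$. The actions in $(t_j,t_{j-1}]$ then contribute at most $C\ell^22^{-j}\log^2T_j\leq a_j$. If $d=3$, the change made by an action has sum zero and is supported in one window. By \eqref{eq:grad}, it contributes at most $C\min\{(1+h)^{-1/2},\ell^3h^{-2}\}$, and the total is at most $C\ell2^{-j}\log^2T_j\leq a_j$. Summing over $j$ proves \eqref{eq:fluct}.

For (a), let $T=\max\{t,\ell^2\}$. We have $|X_t|\leq T^2$ except with probability $Ce^{-cT}$, and $\|P_t\one_A\|_\infty\leq C(\ell^2/T)^{3/2}$. Under $\nu$, Lemma~\ref{lem:bernstein} shows that $|\langle P_t\one_A,\eta-\rho\rangle|>\frac12\ell^\kappa$ with probability at most $C\exp(-cT^{0.004})$. Take a union bound over the boxes within distance $T^4$ of the origin, use \eqref{eq:fluct}, and sum over $\ell\geq n$.

For (b), let $t=n^3$. If $|X_t|\leq t^2$ and $\ell<n$, then Lemma~\ref{lem:smooth} gives
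\[
|\langle P_t\one_A,\eta-\rho\rangle|\leq C\ell^dn^{-2.2}\leq\tfrac12\ell^\kappa
\]
for all relevant $A$. Now sum the failure probability of \eqref{eq:fluct} over $\ell\geq m$.
\end{proof}

The \emph{trace} of the tracer is the point process of the rings of its own clock. Each ring is labeled by the pattern found in the window and by the jump made. Let $\cT_N$ be the trace after time $N$, shifted back to time $0$. It is a function of the record, and it determines $(X_{N+t}-X_N)_{t\geq0}$.

\begin{prop}\label{prop:coupling}
Let $N=n^5$ and $\varepsilon_n(\eta)=\sum_{j=0}^N\P_\eta[\xi_j\notin G_n]$. For all $\eta$ and $\eta'$,
\[
\big\|\P_\eta[\cT_N\in\cdot\,]-\P_{\eta'}[\cT_N\in\cdot\,]\big\|_{\mathrm{TV}}\leq Cn^{-0.72}+\varepsilon_n(\eta)+\varepsilon_n(\eta').
\]
\end{prop}

\begin{proof}
Fix $m$ so large that Lemmas~\ref{lem:doeblin} and~\ref{lem:balance}(b) apply, and that $\E_\nu|V_t-1|\leq\frac14$ in Theorem~\ref{thrm:mixing} with $L=m^2$. We may assume that $n\geq m$. We couple the two processes in at most $n$ rounds, each of duration at most $2n^3+1$.

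In a round, the processes first run independently for time $n^3$. If both are then in $G_m$, we toss a coin that shows heads with probability $c_m$. By Lemma~\ref{lem:doeblin}, we can run the next unit of time so that, given heads, the two environments have $L$-admissible laws $\pi$ and $\pi'$. In that case we make an \emph{attempt}. In all other cases the round ends.

In an attempt, we reset the marked sets and the records, and use the time convention of Section~\ref{sect:mixing}. Let $t=L+n^3$, and let $V_t$ and $V_t'$ be the densities associated with $\pi$ and $\pi'$. On $\cF_t$, both $\P_\pi$ and $\P_{\pi'}$ dominate the measure $(V_t\wedge V'_t)\P_\nu$, which has mass at least $\frac12$. We couple the two records so that they coincide on this common part, which we call a \emph{success}. We then sample the rest of each process up to time $t$ from its conditional law given its own record. Each process has the correct law during the round. After the first success, the processes continue independently.

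Let $\Psi$ be the indicator that $\cT_N$ lies in a given set. Given that an attempt is made, the expectation of $\Psi\one_{\{\text{success}\}}$ for the first process is
\[
\E_\pi\Big[\Psi\,\frac{V_t\wedge V'_t}{V_t};\,S>t\Big].
\]
By Theorem~\ref{thrm:mixing}, this is within $Cn^{-0.72}$ of $\E_\nu[\Psi(V_t\wedge V_t')]$. The same is true for the second process. The expected number of attempts is at most $2$. So the total variation distance is at most $Cn^{-0.72}$ plus the probability that there is no success.

Let $\mathcal E$ be the event that one of the environments is outside $G_n$ at some integer time up to $N$. Suppose that both are in $G_n$ at the start of a round. By Lemma~\ref{lem:balance}(b), with conditional probability at least $c_m/8$ this round either produces a success or causes $\mathcal E$ to occur. Hence the probability of no success is at most $(1-c_m/8)^n+\varepsilon_n(\eta)+\varepsilon_n(\eta')$.
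\end{proof}

\section{Motion of the tracer}\label{sect:limits}

The process $(\xi_t)$ is Feller on a compact space. Indeed, given the clocks, each coordinate of $\xi_t$ is almost surely determined by finitely many initial colors. Let $\mu$ be a weak limit point of $T^{-1}\int_0^T\P_\nu[\xi_t\in\cdot\,]\,dt$ as $T\to\infty$. Then $\mu$ is stationary. Since $G_n$ is closed, Lemma~\ref{lem:balance}(a) gives $\mu(G_n^c)\leq C_Mn^{-M}$. Define
\[
\beta_N(\eta)=\big\|\P_\eta[\cT_N\in\cdot\,]-\P_\mu[\cT_0\in\cdot\,]\big\|_{\mathrm{TV}},
\]
which is non-increasing in $N$.

\begin{lemma}\label{lem:beta}
Under each of $\mu$ and $\nu$, the set $\{\eta:\beta_N(\eta)>N^{-1/8}\}$ has measure at most $C_MN^{-M}$. For $\mu$-almost every and for $\nu$-almost every $\eta$, we have $\beta_N(\eta)\to0$, and the law of $\xi_t$ under $\P_\eta$ converges weakly to $\mu$.
\end{lemma}

\begin{proof}
Under both measures, $\varepsilon_n$ has mean at most $C_Mn^{-M}$. Integrate Proposition~\ref{prop:coupling} over $\eta'$ with respect to $\mu$, with $n=\lfloor N^{1/5}\rfloor$, and apply Markov's inequality. Since $0.72/5>1/8$, this gives the first statement. The Borel--Cantelli lemma then gives $\beta_N(\eta)\to0$.

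Let $g$ be a local function. We can enlarge $W$ to contain its support, and increase $\Lambda$, without changing the law of $(\xi_t)$. The pattern found at the first ring after time $t$ equals the restriction of $\xi_t$ to $W$ except with probability $C_W/\Lambda$. Applying the above to this construction gives
\[
\limsup_{t\to\infty}\Big|\E_\eta g(\xi_t)-\int g\,d\mu\Big|\leq C_g/\Lambda
\]
for almost every $\eta$. Now let $\Lambda\to\infty$ along the integers.
\end{proof}

In particular, the process is mixing under $\P_\mu$. Let $v=\E_\mu X_1$. Fix $\theta\in\R^d$ and put
\[
Y_n=\theta\cdot(X_n-vn),\qquad s_n^2=\E_\mu Y_n^2,\qquad\chi_n(\eta)=\E_\eta Y_n.
\]
Below, $\|\cdot\|$ is the norm of $L^2(\mu)$, and constants may depend on $\theta$. The next proof uses a doubling argument in the style of Ibragimov \cite{Ibr}.

\begin{lemma}\label{lem:MW}
There exists $c>0$ such that $\|\chi_n\|\leq Cn^{1/2-c}$. If $s_n=o(\sqrt n)$, then $\chi_n$ converges in $L^2(\mu)$.
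\end{lemma}

\begin{proof}
The variable $Y_{N+n}-Y_N$ is a function of $\cT_N$, and it has mean zero under $\P_\mu$. By the Cauchy--Schwarz inequality,
\[
\big(\E_\eta[Y_{N+n}-Y_N]\big)^2\leq2\beta_N(\eta)\big(\E_\eta(Y_{N+n}-Y_N)^2+s_n^2\big).
\]
The left side is also at most $Cn^2$. Integrating over $\eta$ and using Lemma~\ref{lem:beta}, we get
\begin{equation}\label{eq:chi}
\|\chi_{N+n}-\chi_N\|\leq2N^{-1/16}s_n+C_MnN^{-M}.
\end{equation}
Let $\epsilon=1/64$ and take $N=\lceil n^\epsilon\rceil$. Since $|\chi_n-(\chi_{N+n}-\chi_N)|\leq CN$,
\begin{equation}\label{eq:chi2}
\|\chi_n\|\leq C\big(n^\epsilon+n^{-\epsilon/16}s_n\big).
\end{equation}
By the Markov property and stationarity,
\begin{equation}\label{eq:double}
|s_{2n}^2-2s_n^2|\leq2s_n\|\chi_n\|.
\end{equation}
Hence the numbers $a_j=1+2^{-j}s_{2^j}^2$ satisfy $a_{j+1}\leq(1+C2^{-cj})a_j$, so they are bounded. As $s_n$ is subadditive, the binary expansion of $n$ gives $s_n\leq C\sqrt n$. The first claim now follows from \eqref{eq:chi2}.

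Suppose that $s_n\geq n^{2\epsilon}$ for some large $n$. Then \eqref{eq:chi2} and \eqref{eq:double} give
\[
s_{2n}^2\geq2s_n^2(1-Cn^{-\epsilon/16})\geq(2n)^{4\epsilon}.
\]
Iterating, we find that $2^{-j}s_{2^jn}^2$ stays bounded away from zero. So if $s_n=o(\sqrt n)$, then $s_n\leq Cn^{1/32}$ for all $n$. By \eqref{eq:chi}, $\|\chi_{N+n}-\chi_N\|\leq CN^{-1/32}$ whenever $n\leq N$. Thus $(\chi_n)$ is a Cauchy sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Part (iii) is contained in Lemma~\ref{lem:beta}. Under $\P_\mu$, part (i) along integer times follows from the ergodic theorem. Part (ii) along integer times follows from Lemma~\ref{lem:MW} and Theorem~\ref{thrm:MW}, applied to the chain $(\xi_k,X_k-X_{k-1})$. This also gives $s_n^2/n\to\theta\cdot\Sigma\theta$. Both parts extend to real times, since the number of jumps in a unit interval is dominated by a Poisson variable.

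For fixed $N$, replacing $X_t$ by $X_{N+t}-X_N$ does not affect the limits in (i) and (ii). The law of this shifted process under $\P_\eta$ is within $\beta_N(\eta)$ of the law of $X$ under $\P_\mu$. Letting $N\to\infty$ proves (i) and (ii) for $\nu$-almost every $\eta$.

It remains to identify the kernel of $\Sigma$. If $\theta$ is orthogonal to every possible jump, then $\theta\cdot X_t=0$. Conversely, suppose that $\theta\cdot\Sigma\theta=0$. By Lemma~\ref{lem:MW}, $\chi_n$ converges in $L^2(\mu)$ to a function $\chi$ of mean zero. Under $\P_\mu$, the process $Y_n+\chi(\xi_n)-\chi(\xi_0)$ is a martingale with stationary increments and variance $o(n)$, so it vanishes. Define
\[
Y^*=\lim_{n\to\infty}\frac1n\sum_{k=1}^nY_k
\]
whenever the limit exists. By the ergodic theorem, $Y^*=\chi(\xi_0)$ almost surely under $\P_\mu$. So we can fix a configuration $\eta$ that belongs to $G_m$ for all large $m$, and for which $Y^*$ is $\P_\eta$-almost surely constant.

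Let $Y^{**}$ be the same functional of the path $(X_{1+t}-X_1)_{t\geq0}$, so that $Y^*=Y_1+Y^{**}$. On the event $X_1=0$, the variable $Y^{**}$ is $\P_\eta$-almost surely constant. Hence $Y^*$ is $\P_\pi$-almost surely constant for each of the laws $\pi$ that Theorem~\ref{thrm:simple} associates with $\eta$. Letting $m\to\infty$, we see that $Y^*$ is $\P_\nu$-almost surely constant.

Under $\P_\nu$ and given $\cF_1$, the colors outside a finite set are independent with mean $\rho$. So the law of $\xi_1$ is absolutely continuous with respect to $\nu$, and $Y^{**}$ is almost surely equal to the same constant as $Y^*$. Therefore $\theta\cdot X_1$ is $\P_\nu$-almost surely constant. But $X_1$ equals $0$ with positive probability, and it equals any given possible jump $z$ with positive probability. Thus $\theta\cdot z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:driven}]
The driven tracer is conservative, with $\alpha(\sigma,\sigma,z)=a(z)(1-\sigma(z))$. Its possible jumps span $\R^d$, so the first statement follows from Theorem~\ref{thrm:main}.

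For the second we use the standard fluctuation symmetry; see \cite{LS}. Between jumps of the tracer, the environment evolves by symmetric exclusion with killing at the total jump rate. This semigroup is self-adjoint in $L^2(\nu)$. The operator that shifts the environment by $z$ when $z$ is vacant is the adjoint of the one for $-z$. Hence the probability densities of a tracer path with jumps $z_1,\dots,z_k$ and of its time reversal have ratio $\prod_ia(z_i)/a(-z_i)$. It follows that
\[
\P_\nu[X_t=x]=e^{F\cdot x}\,\P_\nu[X_t=-x],
\]
and so $\P_\nu[F\cdot X_t\leq-\sqrt t\,]\leq e^{-\sqrt t}$. If $F\neq0$ and $F\cdot v\leq0$, this contradicts (ii), because $F\cdot\Sigma F>0$.
\end{proof}

\appendix
\section{Appendix: Standard concentration and limit theorems}

\begin{lemma}[Bernstein inequality for martingales \cite{DZ}]\label{lem:bernstein}
Let $\mathcal M$ be a martingale in discrete or continuous time with $\mathcal M_0=0$. Suppose that its jumps are at most $B$ in absolute value and that its predictable quadratic variation is at most $V$. Then, for $a>0$,
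\[
\P\big[\sup\nolimits_u|\mathcal M_u|\geq a\big]\leq2\exp\Big\{-\frac{a^2}{2(V+Ba)}\Big\}.
\]
\end{lemma}

\begin{lemma}[Exponential formula]\label{lem:poisson}
If $(u_k)$ is a Poisson process of rate $\lambda$ and $g\geq0$, then
\[
\E\exp\Big\{\sum_kg(u_k)\Big\}=\exp\Big\{\lambda\int(e^{g(u)}-1)\,du\Big\}.
\]
\end{lemma}

\begin{thrm}[Maxwell and Woodroofe \cite{MW}, Peligrad and Utev \cite{PU}]\label{thrm:MW}
Let $(\omega_k)$ be a stationary ergodic Markov chain, let $g$ be a centered square integrable function with values in $\R^d$, and let $U_n=\sum_{k=1}^ng(\omega_k)$. Suppose that $\sum_nn^{-3/2}\|\E[U_n\mid\omega_0]\|_2<\infty$. Then $\operatorname{Cov}(U_n)/n$ converges to a matrix $\Sigma$, and $(n^{-1/2}U_{\lfloor nt\rfloor})_{t\geq0}$ converges in law to a Brownian motion with covariance $\Sigma$.
\end{thrm}

These papers treat real-valued $g$. The vector version follows by applying the martingale approximation of \cite{MW} and the tightness result of \cite{PU} to each coordinate.

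\begin{thebibliography}{99}

\bibitem{ASV} L.~Avena, R.~S. dos Santos, and F.~V\"ollering.
\newblock Transient random walk in symmetric exclusion: limit theorems and an Einstein relation.
\newblock {\em ALEA}, 10:693--709, 2013.

\bibitem{BV} S.~A. Bethuelsen and F.~V\"ollering.
\newblock Random walks on random walks: non-perturbative results in high dimensions.
\newblock Preprint, 2024.

\bibitem{BBL} J.~Borcea, P.~Br\"and\'en, and T.~M. Liggett.
\newblock Negative dependence and the geometry of polynomials.
\newblock {\em Journal of the American Mathematical Society}, 22:521--567, 2009.

\bibitem{Bra} P.~Br\"and\'en.
\newblock Polynomials with the half-plane property and matroid theory.
\newblock {\em Advances in Mathematics}, 216:302--320, 2007.

\bibitem{CKR} G.~Conchon-Kerjan, D.~Kious, and P.-F. Rodriguez.
\newblock Sharp threshold for the ballisticity of the random walk on the exclusion process.
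\newblock Preprint, 2024.

\bibitem{DZ} K.~Dzhaparidze and J.~H. van Zanten.
\newblock On Bernstein-type inequalities for martingales.
\newblock {\em Stochastic Processes and their Applications}, 93:109--117, 2001.

\bibitem{FPSV} P.~A. Ferrari, E.~Presutti, E.~Scacciatelli, and M.~E. Vares.
\newblock The symmetric simple exclusion process, I: Probability estimates.
\newblock {\em Stochastic Processes and their Applications}, 39:89--105, 1991.

\bibitem{GS} P.~Gracar and A.~Stauffer.
\newblock Random walks in random conductances: decoupling and spread of infection.
\newblock {\em Stochastic Processes and their Applications}, 129:3547--3569, 2019.

\bibitem{HKT} M.~R. Hil\'ario, D.~Kious, and A.~Teixeira.
\newblock Random walk on the simple symmetric exclusion process.
\newblock {\em Communications in Mathematical Physics}, 379:61--101, 2020.

\bibitem{HS} F.~Huveneers and F.~Simenhaus.
\newblock Random walk driven by simple exclusion process.
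\newblock {\em Electronic Journal of Probability}, 20, 2015.

\bibitem{Ibr} I.~A. Ibragimov.
\newblock A note on the central limit theorem for dependent random variables.
\newblock {\em Theory of Probability and its Applications}, 20:135--141, 1975.

\bibitem{JO} A.~Johansson and A.~\"Oberg.
\newblock Square summability of variations of $g$-functions and uniqueness of $g$-measures.
\newblock {\em Mathematical Research Letters}, 10:587--601, 2003.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan.
\newblock Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions.
\newblock {\em Communications in Mathematical Physics}, 104:1--19, 1986.

\bibitem{LOV} C.~Landim, S.~Olla, and S.~B. Volchan.
\newblock Driven tracer particle in one dimensional symmetric simple exclusion.
\newblock {\em Communications in Mathematical Physics}, 192:287--307, 1998.

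\bibitem{LS} J.~L. Lebowitz and H.~Spohn.
\newblock A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics.
\newblock {\em Journal of Statistical Physics}, 95:333--365, 1999.

\bibitem{Lou} M.~Loulakis.
\newblock Einstein relation for a tagged particle in simple exclusion processes.
\newblock {\em Communications in Mathematical Physics}, 229:347--367, 2002.

\bibitem{MW} M.~Maxwell and M.~Woodroofe.
\newblock Central limit theorems for additive functionals of Markov chains.
\newblock {\em Annals of Probability}, 28:713--724, 2000.

\bibitem{PU} M.~Peligrad and S.~Utev.
\newblock A new maximal inequality and invariance principle for stationary sequences.
\newblock {\em Annals of Probability}, 33:798--815, 2005.

\bibitem{PSSS} Y.~Peres, A.~Sinclair, P.~Sousi, and A.~Stauffer.
\newblock Mobile geometric graphs: detection, coverage and percolation.
\newblock {\em Probability Theory and Related Fields}, 156:273--305, 2013.

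\bibitem{SVY} S.~Sethuraman, S.~R.~S. Varadhan, and H.-T. Yau.
\newblock Diffusive limit of a tagged particle in asymmetric simple exclusion processes.
\newblock {\em Communications on Pure and Applied Mathematics}, 53:972--1006, 2000.

\bibitem{SS} A.~Sinclair and A.~Stauffer.
\newblock Mobile geometric graphs, and detection and communication problems in mobile wireless networks.
\newblock {\em arXiv}, 1005.1117, 2010.

\end{thebibliography}
\end{document}
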